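\documentclass[12pt,oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}

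\begin{document}

\title{A finiteness theorem for Hilbert modular forms of low weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hilbert modular forms of weights $(k,1,\dots,1)$ without complex multiplication are expected to become scarce as the degree of the base field grows. We prove that for each odd $k>1$ only finitely many such newforms have bounded root conductor, over all totally real fields together. More generally, we bound the degree of the base field in terms of the root conductor and of the amount by which the weights exceed one.

The proof combines a trace inequality for Hecke eigenvalues with a large sieve inequality which is uniform in the degree. It uses the zero-free half-plane for Dedekind zeta functions established in recent preprints.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $d$. Hilbert modular forms of partial weight one are not counted by any known dimension formula. For a long time the only available examples were CM forms, until Moy and Specter found in \cite{MS15} a non-CM newform of weights $(5,1)$ over $\Q(\sqrt5)$. Porat showed in \cite{Po20} that the weights $(k,1,\dots,1)$ are the ones for which Lubin-Tate $(\varphi_q,\Gamma)$-modules can describe the Galois representations of finite slope forms. This description applies on the $F_p$-analytic locus of the eigenvariety, which should contain all the classical points of these weights. If $p$ is inert, the codimension he suggests gives this locus dimension $2-d$ up to twist. Non-CM forms of weights $(k,1,\dots,1)$ should therefore be accidents, which become less likely as $d$ grows.

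In this article we prove a theorem of this kind. Let $f$ be a cuspidal Hilbert newform over $F$ of level $\fn$, with weights $k_\tau\geq1$ of the same parity. We define its \emph{excess} and its \emph{root conductor} by
\[
\kappa=\sum_{\tau:F\rightarrow\R}(k_\tau-1),\qquad R=\left(D_F\,\N\fn\right)^{1/d},
\]
where $D_F$ is the discriminant of $F$. In weights $(k,1,\dots,1)$ the excess is $k-1$.\\

\textbf{Theorem A.} \emph{Fix $\kappa_0$ and $R_0$. There are only finitely many pairs $(F,f)$, where $F$ is a totally real field of any degree and $f$ is a non-CM newform over $F$ with $0<\kappa\leq\kappa_0$ and $R\leq R_0$.}\\

There are infinite towers of totally real fields with constant root discriminant, so the bound on $R$ does not by itself restrict $F$ to a finite set. Indeed, the theorem is false for CM forms and false for $\kappa=0$ (see $\mathsection5.3$). It follows from a bound for the degree.\\

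\textbf{Theorem B.} \emph{There is an absolute constant $C$ such that every non-CM newform with $\kappa>0$ satisfies}
\[
d\leq v^{Cv},\qquad\text{\emph{where }}v=\kappa\log(3R).
\]

Thus in weights $(k,1,\dots,1)$, with $k$ fixed and $d$ large, a non-CM form has root conductor at least $d^{\,c_k/\log\log d}$ for some $c_k>0$.

One input of the proof is very recent. We use that no Dedekind zeta function vanishes in a certain fixed half-plane $\re s>\theta$ with $\theta<1$. This is Theorem 17.1 of the preprint \cite{Li26}, which builds on \cite{OA26}; see \cite{FSW26} for an account of another version, due to Cureton and Thorner. It is the only unrefereed result that we use, and it enters only through Lemma 3.5, for the field $F$ itself. We assume neither the Ramanujan conjecture nor, in Theorems A and B, any hypothesis on the zeros of other $L$-functions. With such a hypothesis the conclusion is much stronger (see Theorem 5.2 for the precise assumption).\\

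\textbf{Theorem C.} \emph{Assume the Riemann hypothesis for Rankin-Selberg $L$-functions. There is an absolute constant $C$ such that every non-CM newform with $\kappa>0$ satisfies}
\[
d\leq C\kappa\log\log\left(16D_F\,\N\fn\right).
\]

Here is the idea. Let $\lambda(\fq)$ be the unitarily normalized Hecke eigenvalue of $f$ at a prime $\fq$. The number $b_\fq=|\lambda(\fq)|^2$ is algebraic and totally nonnegative, and its denominator has size at most $\N\fq^{\kappa/d}$. So it is nearly an algebraic integer for all $\fq$ of norm up to $\exp(d/40\kappa)$. By the argument of Schur and Siegel, the conjugates of such a number have mean noticeably larger than $1$, unless the number is $0$ or $1$. On the other hand, Rankin-Selberg theory says that $b_\fq$ has mean $1$ as $\fq$ varies. The Galois conjugates of $f$, of which there are at least $d/\kappa$, therefore share a bias at the small primes. These primes are too small for the known prime number theorems to apply to any one conjugate. However, a large sieve shows that only a few forms can share a bias. The technical point is that the sieve may not lose a factor $\log D_F$, since that factor is already as large as $d$.

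The ingredients have the following sources. Integrality was first played against Rankin's mean value by Deligne and Serre \cite{DS74}, in weight one. The trace inequality is a variant of Siegel's \cite{Si45}, proved with an auxiliary function as in Smyth \cite{Sm84}. Amoroso and Dvornicich \cite{AD03} used small primes to produce numbers of small height in their work on class groups of CM fields. The passage from a bias at small primes to the large sieve is Linnik's, and was adapted to automorphic forms by Duke and Kowalski \cite{DK00}. Our sieve follows the method of \cite{BTZ22} and \cite{TZ21}; we give a full proof because we need constants independent of $F$. The closest finiteness theorem known to us is that of Chenevier \cite{Ch20}, in which the field is fixed and the rank varies. For partial weight one forms in $p$-adic families over a fixed field, see \cite[$\mathsection7$]{St21}.

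Our results concern classical forms only, and do not answer Question 1.1 of \cite{Po20} on overconvergent forms. The method also gives nothing when $\kappa$ is large compared with $d$. In particular, we do not settle the following.

\begin{question}
For fixed $F\neq\Q$ and $\fn$, is every newform of level $\fn$ and weights $(k,1,\dots,1)$ a CM form once $k$ is large enough?
\end{question}

\subsection{Structure of the article}

In $\mathsection2$ we bound the denominators of the Hecke eigenvalues and deduce the bias at small primes. In $\mathsection3$ we introduce two families of symmetric powers and estimate their Rankin-Selberg $L$-functions uniformly in $F$. The large sieve inequality is proved in $\mathsection4$. In $\mathsection5$ we prove the three theorems and give some examples.

\subsection{Notations and conventions}

Newforms are cuspidal, and have a central character $\psi$ of finite order. We write $\pi$ for the unitary automorphic representation generated by $f$. We say $f$ is CM if $\pi\cong\pi\otimes\chi$ for a nontrivial character $\chi$. We set
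\[
\cL=d\log(3R)=\log\left(3^dD_F\,\N\fn\right),
\]
so that $d\leq\cL$. The letters $c$ and $C$ denote positive absolute constants which may change from line to line. All implied constants are absolute; in particular, they do not depend on $d$.

Theorems B and C are trivial if $\kappa\geq d$. \emph{From now on, except in $\mathsection5.3$, we assume that $f$ is not CM and that $0<\kappa<d$.} Then some weight equals $1$, so all the weights are odd.

For an algebraic number $y$, we let $\M(y)$ be the mean of its complex conjugates, and we put
\[
\den(y)=\sum_{w\nmid\infty}n_w\log\max\{1,|y|_w\}.
\]
Here $w$ runs over the finite places of any number field $E$ containing $y$. If $w\mid p$, then $|\cdot|_w$ extends the usual absolute value of $\Q_p$, and $n_w=[E_w:\Q_p]/[E:\Q]$.

\section{Hecke eigenvalues in low weight}

This section contains the algebraic part of the argument. Its main result is Proposition 2.2.

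\subsection{Denominators}

Write $L(s,\pi)=\sum\lambda(\fa)\N\fa^{-s}$. For $\fq\nmid\fn$ the Satake parameters $\alpha_\fq,\beta_\fq$ are the roots of $T^2-\lambda(\fq)T+\psi(\fq)$, and $\overline{\lambda(\fq)}=\psi(\fq)^{-1}\lambda(\fq)$. We use the following facts from \cite[$\mathsection\mathsection1$-$2$]{Sh78}. As the weights are odd, our normalization of the eigenvalues differs from Shimura's by integral powers of the norm.
\begin{enumerate}
\item The $\lambda(\fa)$ lie in a number field. For $\sigma\in\Aut(\C)$ there is a newform $f^\sigma$ of level $\fn$, with eigenvalues $\sigma(\lambda(\fa))$, character $\sigma\circ\psi$ and weights $(k_{\sigma^{-1}\circ\tau})_\tau$.
\item The numbers
\[
a(\xi)=\lambda(\xi\mathcal{O}_F)\prod_\tau\tau(\xi)^{(k_\tau-1)/2},
\]
for totally positive $\xi\in\mathcal{O}_F$, are the Fourier coefficients of a holomorphic Hilbert cusp form on a congruence subgroup.
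\end{enumerate}
By the $q$-expansion principle \cite[$\mathsection6$]{Ra78}, the $a(\xi)$ have bounded denominators. Each $f^\sigma$ is again non-CM, with the same $\kappa$ and $R$.

For $\fq\nmid\fn$, set
\[
b_\fq=\psi(\fq)^{-1}\lambda(\fq)^2=|\lambda(\fq)|^2.
\]
Applying this formula to each $f^\sigma$ shows that all conjugates of $b_\fq$ are real and nonnegative.

\begin{lem}
$\den(b_\fq)\leq\frac{\kappa}{d}\log\N\fq$.
\end{lem}

\begin{proof}
Choose $h\geq1$ such that $\fq^h$ has a totally positive generator $\xi$. Let $w$ be a finite place of a sufficiently large number field, and suppose that $|\lambda(\fq)|_w>1$. Then one Satake parameter has absolute value $|\lambda(\fq)|_w$ and the other has absolute value less than $1$. Hence $|\lambda(\fq^r)|_w=|\lambda(\fq)|_w^r$ for all $r$, and
\[
|a(\xi^{2r})|_w=\Big(|b_\fq|_w^{h}\prod_\tau|\tau(\xi)|_w^{k_\tau-1}\Big)^{r}.
\]
This is bounded in $r$, so
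\[
\log\max\{1,|b_\fq|_w\}\leq-\frac1h\sum_\tau(k_\tau-1)\log|\tau(\xi)|_w.
\]
The right side is nonnegative, so the inequality also holds at the other finite places. Now multiply by $n_w$ and sum over $w$, using that $-\sum_{w\nmid\infty}n_w\log|\tau(\xi)|_w=\frac hd\log\N\fq$ for each $\tau$.
\end{proof}

\subsection{A trace inequality}

We set
\[
x=\frac{d}{40\kappa},\qquad X=e^{x}.
\]

\begin{prop}
Let $\fq\nmid\fn$ be a prime with $\N\fq\leq X$. Then $b_\fq=0$, or $b_\fq=1$, or $\M(b_\fq)\geq1+\frac1{20}$.
\end{prop}

\begin{proof}
For real $t>0$ with $t\neq1$ we have
\begin{equation}\label{aux}
t-\log|t(t-1)|\geq\tfrac{11}{10}.
\end{equation}
Indeed, if $t<1$ then the left side is at least $\log4$. If $t>1$ then it is at least $t-2\log(t-\frac12)$, whose minimum is $\frac52-2\log2>\frac{11}{10}$.

Suppose that $y=b_\fq(b_\fq-1)$ is nonzero. By the product formula and Lemma 2.1, the mean of $\log|\sigma(y)|$ over the embeddings $\sigma$ of $\Q(b_\fq)$ is
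\[
-\sum_{w\nmid\infty}n_w\log|y|_w\geq-2\den(b_\fq)\geq-\tfrac1{20}.
\]
Averaging \eqref{aux} over the conjugates of $b_\fq$ gives $\M(b_\fq)\geq\frac{11}{10}-\frac1{20}$.
\end{proof}

\section{Symmetric powers and their $L$-functions}

The first and third alternatives of Proposition 2.2 are detected by the symmetric square, and the second by the symmetric fourth power. In this section we collect what we need about both.

\subsection{The representations $\Pi_i$}

Fix $m\in\{2,4\}$. By \cite{GJ78}, \cite{Ki03} and \cite{He09}, there is an automorphic representation $\Pi=\Sym^m\pi\otimes\psi^{-m/2}$ of $\GL_{m+1}$ over $F$, with the expected local parameter at every place. It is self-dual and has trivial central character. At a real place $\tau$, the restriction of its parameter to $\C^\times$ is
\begin{equation}\label{arch}
\bigoplus_{|l|\leq m/2}(z/\overline z)^{l(k_\tau-1)}.
\end{equation}
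At $\fq\nmid\fn$, its Satake class has eigenvalues $(\alpha_\fq/\beta_\fq)^l$ for $|l|\leq m/2$. The characteristic polynomial of this class has coefficients in $\mathbb{Z}[b_\fq]$, and its trace is
\begin{equation}\label{traces}
b_\fq-1\quad\text{if }m=2,\qquad b_\fq^2-3b_\fq+1\quad\text{if }m=4.
\end{equation}

Let $E_m$ be the totally real field generated by the coefficients of all these characteristic polynomials, and let $n=[E_m:\Q]$. By strong multiplicity one, $f^\sigma$ and $f^{\sigma'}$ give isomorphic representations of $\GL_{m+1}$ exactly when $\sigma$ and $\sigma'$ agree on $E_m$. We obtain pairwise nonisomorphic representations $\Pi_1,\dots,\Pi_n$, indexed by the embeddings of $E_m$.

Write $A_i(\fq)$ for the Satake class of $\Pi_i$ and $\lambda_i(\fq)$ for its trace, and extend $\lambda_i$ multiplicatively to squarefree ideals prime to $\fn$. Then $\frac1n\sum_i\lambda_i(\fq)$ is obtained by applying $\M$ to \eqref{traces}.

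\begin{lem}
1. Each $\Pi_i$ is cuspidal.

2. $n\geq d/\kappa$.
\end{lem}

\begin{proof}
For (1), it suffices to treat $\Pi$. If $m=2$, cuspidality holds because $f$ is not CM \cite{GJ78}. If $m=4$, then by \cite[Theorem 3.3.7]{KS02} it can fail only when $\pi$ is of tetrahedral or octahedral type. In these cases $\Pi$ has a two-dimensional isobaric summand which is a sum of characters of finite order, or is induced from a character of finite order. The trivial character would then occur twice in \eqref{arch}, which is false when $k_\tau>1$.

For (2), note that by \eqref{arch} each $\Pi_i$ determines the set $J_i$ of places at which the corresponding conjugate of $f$ has weight greater than $1$. We have $0<|J_i|\leq\kappa$. The $J_i$ cover all $d$ real places, because $\Aut(\C)$ permutes the embeddings of $F$ transitively.
\end{proof}

\subsection{Estimates uniform in the degree}

We remove the Euler factors at $\fn$ from the Rankin-Selberg $L$-function of $\Pi_i\times\Pi_j$, and write
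\[
L_{ij}(s)=\prod_{\fq\nmid\fn}L_{ij,\fq}(s)=\sum_{\fa}\frac{\lambda_{ij}(\fa)}{\N\fa^{s}},\qquad L_{ij,\fq}(s)=\det\left(1-\frac{A_i(\fq)\otimes A_j(\fq)}{\N\fq^{s}}\right)^{-1}.
\]
We recall the standard analytic properties (\cite{JS81}, \cite{JPSS83}, \cite{MW89}, \cite{GS01}). The product converges absolutely for $\re s>1$. The completed $L$-function satisfies a functional equation and is bounded in vertical strips away from its poles. As the $\Pi_i$ are self-dual with trivial central character, it is entire if $i\neq j$, and has only simple poles at $0$ and $1$ if $i=j$. Let $r_i>0$ be the residue of $L_{ii}$ at $1$.

By \cite[Theorem 1]{BB11}, the exponents of every local component of $\pi$ and of its conjugates are at most $7/64$ in absolute value. So the eigenvalues of $A_i(\fq)$ have absolute value at most $\N\fq^{7/16}$. For the same reason, the inverse roots of every local Rankin-Selberg factor, ramified or not, have absolute value at most $\N\fq^{7/8}$. In particular,
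\begin{equation}\label{right}
\zeta(2)^{-25d}\leq|L_{ij}(s)|\leq\zeta(2)^{25d}\qquad\text{for }\re s\geq3.
\end{equation}

Set $\Phi_{ij}(s)=s(s-1)L_{ij}(s)$. This is an entire function with no zeros in $\re s>1$. We write $t$ for the imaginary part of $s$.

\begin{lem}
1. For $\re s\geq-10$ we have $|\Phi_{ij}(s)|\leq e^{C\cL}(3+|t|)^{Cd}$.

2. The disc $|\rho-(3+\sqrt{-1}\,t)|\leq6$ contains $O(\cL\log(3+|t|))$ zeros $\rho$ of $\Phi_{ij}$. For $0\leq\re s\leq3$, summing over these zeros, we have
\[
\frac{\Phi_{ij}'}{\Phi_{ij}}(s)=\sum_\rho\frac1{s-\rho}+O\left(\cL\log(3+|t|)\right).
\]
\end{lem}

\begin{proof}
If $\fq^a$ exactly divides $\fn$ with $a\geq1$, then the ramification breaks of the two-dimensional parameters at $\fq$ are at most $a$. The same is true for the parameter of $\Pi_i\times\Pi_j$, so its conductor exponent is at most $25(a+1)\leq50a$. Thus the conductor in the functional equation is at most $D_F^{25}\N\fn^{50}\leq e^{C\cL}$.

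By \eqref{arch}, the gamma factor is a product of at most $25d$ terms $\Gamma_\R(s+\mu)$, where the $\mu$ are nonnegative integers with $\sum\mu\ll d+\kappa\ll\cL$. On the line $\re s=-23/2$ we have $1-\overline s=s+24$. The relation $\Gamma(z+1)=z\Gamma(z)$ then gives
\[
\left|\frac{\Gamma_\R(1-s+\mu)}{\Gamma_\R(s+\mu)}\right|\leq\left(C(1+\mu)(3+|t|)\right)^{12}.
\]
On the same line, the inverse of the Euler factor at $\fq\mid\fn$ is bounded by $\N\fq^C$. So the functional equation and \eqref{right} give (1) on this line. For $\re s\geq3$ it follows from \eqref{right}. In between, apply the Phragm\'en-Lindel\"of principle to $\Phi_{ij}(s)/(s+20)^{Cd}$.

Part (2) follows from (1) and the lower bound in \eqref{right}, by Jensen's formula and Landau's lemma \cite[$\mathsection3.9$, Lemma $\alpha$]{Ti86} on the disc of radius $12$ about $3+\sqrt{-1}\,t$.
\end{proof}

We also need the following positivity property, which plays the same role in \cite{BTZ22} and \cite{TZ21}.

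\begin{lem}
For every $\fa$, the matrix $(\lambda_{ij}(\fa))_{i,j}$ is real and positive semidefinite. If $\fa$ is squarefree and prime to $\fn$, then $\lambda_{ij}(\fa)=\lambda_i(\fa)\lambda_j(\fa)$.
\end{lem}

\begin{proof}
For $\fq\nmid\fn$, Cauchy's identity gives $\lambda_{ij}(\fq^r)=\sum_\nu s_\nu(A_i(\fq))s_\nu(A_j(\fq))$, where $\nu$ runs over the partitions of $r$ and $s_\nu$ is the Schur polynomial. The values $s_\nu(A_i(\fq))$ are real, as the characteristic polynomials are. By multiplicativity, $(\lambda_{ij}(\fa))$ is a Gram matrix of real vectors. The second claim is the case $r=1$.
\end{proof}

\subsection{Small primes}

We now state the input from \cite[Theorem 17.1]{Li26}.

\begin{thm}
There is an absolute constant $\theta\in[\frac12,1)$ such that, for every number field, the Dedekind zeta function has no zero in $\re s>\theta$.
\end{thm}

\begin{lem}
For $y\geq2$ we have
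\[
\sum_{\N\fq\leq y,\ \fq\nmid\fn}\log\N\fq=y+O(\cL y^{1-c}).
\]
Consequently, for $y\geq4$,
\[
\sum_{\sqrt y<\N\fq\leq y,\ \fq\nmid\fn}\frac1{\N\fq}=\log2+O(\cL y^{-c}).
\]
\end{lem}

\begin{proof}
By Theorem 3.4 and the functional equation, the nontrivial zeros $\rho$ of $\zeta_F$ satisfy $1-\theta\leq\re\rho\leq\theta$. The explicit formula of \cite[$\mathsection7$]{LO77}, whose constants are absolute, gives
\[
\sum_{\N\fq^r\leq y}\log\N\fq=y-\sum_{|\operatorname{Im}\rho|\leq y}\frac{y^\rho}{\rho}+O(\cL\log^2y).
\]
There are $O(\cL\log(3+|t|))$ zeros with $|\operatorname{Im}\rho-t|\leq1$, by \cite[$\mathsection5$]{LO77}. So the sum over zeros is $O(\cL y^\theta\log^2y)$. The terms with $r\geq2$ contribute $O(d\sqrt y\log^2y)$, and the primes dividing $\fn$ contribute at most $\cL$. This proves the first estimate. The second follows by partial summation.
\end{proof}

\section{A large sieve inequality}

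We keep $m$ and $\Pi_1,\dots,\Pi_n$ as above. Let $\cP$ be a finite set of primes not dividing $\fn$, and put
\[
B=\max_i\prod_{\fq\in\cP}L_{ii,\fq}(1).
\]
This section is devoted to the following estimate.

\begin{thm}
There is an absolute constant $C_1\geq1$ such that for $T\geq C_1\cL$,
\[
\sum_{\fa}\frac1{\N\fa}\Big(\frac1n\sum_{i=1}^n\lambda_i(\fa)\Big)^2\leq\frac{24BT}{n\cL}+e^{-T/4},
\]
where $\fa$ runs over the squarefree products of primes of $\cP$ with $e^T\leq\N\fa\leq e^{2T}$.
\end{thm}

The residues $r_i$ do not appear in the bound. This matters because we can only bound them by $e^{C\cL}$. They will be cancelled by sieving with the primes outside $\cP$.

\subsection{Smoothed sums}

Let $Z$ be a Gaussian random variable with mean $0$ and variance $2\cL$. For $T\geq\cL$ and $y\in\R$, set
\[
W_T(y)=\mathrm{Prob}(y-2T\leq Z\leq y-T).
\]
Then $0\leq W_T\leq1$. We have $W_T\geq\frac18$ on $[T,2T]$, since there the interval for $Z$ contains one of $\pm[0,\frac12\sqrt{\cL}]$. Markov's inequality for $e^{3Z}$ gives
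\begin{equation}\label{tail}
W_T(y)\leq e^{9\cL+6T-3y}.
\end{equation}
Finally, the Laplace transform of $W_T$ is
\[
\widehat W_T(w)=\int_\R W_T(y)e^{wy}\,dy=e^{\cL w^2}\,\frac{e^{2Tw}-e^{Tw}}{w}.
\]

For squarefree $\fd$ prime to $\fn$, put $g_i(\fd)=\prod_{\fq\mid\fd}\left(1-L_{ii,\fq}(1)^{-1}\right)$. We have $0<g_i(\fq)<1$, because $\log L_{ii,\fq}(1)=\sum_r\frac1r(\Tr A_i(\fq)^r)^2\N\fq^{-r}$ is finite and positive.

\begin{lem}
For $T\geq\cL$ and squarefree $\fd$ prime to $\fn$,
\[
\sum_{\fd\mid\fa}\frac{\lambda_{ij}(\fa)}{\N\fa}W_T(\log\N\fa)=\delta_{ij}\,T\,r_i\,g_i(\fd)+O\left(\N\fd^{40}e^{C\cL-T/2}\right).
\]
\end{lem}

\begin{proof}
The left side is
\[
\frac1{2\pi\sqrt{-1}}\int_{\re w=2}L_{ij}(1+w)\prod_{\fq\mid\fd}\left(1-L_{ij,\fq}(1+w)^{-1}\right)\widehat W_T(w)\,dw.
\]
Move the contour to $\re w=-\frac12$. The only possible pole is at $w=0$, and it gives the main term. On the new line, the factor at $\fq$ is at most $1+(1+\N\fq^{1/2})^{25}\leq\N\fq^{40}$. Writing $t=\operatorname{Im}w$, we also have $|\widehat W_T(w)|\leq4e^{\cL/4-\cL t^2-T/2}$. Since $d\leq\cL$,
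\[
\int_\R(3+|t|)^{Cd}e^{-\cL t^2}\,dt\leq e^{C'\cL}
\]
for an absolute constant $C'$. The error term now follows from Lemma 3.2(1).
\end{proof}

\begin{lem}
There is an absolute constant $C_0$ such that, with $z=e^{C_0\cL}$, the sum $H_i=\sum_{\N\fa\leq z}\lambda_{ii}(\fa)/\N\fa$ satisfies $r_i\cL\leq3H_i$.
\end{lem}

\begin{proof}
Apply Lemma 4.2 with $i=j$ and $\fd=\mathcal{O}_F$. Take $T$ to be a fixed multiple of $\cL$, large enough that the error is at most $1$. By \eqref{tail}, the terms with $\N\fa>z$ contribute at most $e^{9\cL+6T}z^{-1}L_{ii}(3)$. By \eqref{right}, this is at most $1$ if $C_0$ is large. Hence $r_i\cL\leq Tr_i\leq H_i+2$. We conclude since $H_i\geq1$.
\end{proof}

\subsection{Selberg weights}

Let $z$ be as in Lemma 4.3. Let $\cD$ be the set of squarefree ideals of norm at most $z$ which are prime to $\fn$ and to every prime of $\cP$. Then $|\cD|\leq z^2\zeta_F(2)\leq e^{C\cL}$. Put
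\[
G_i=\sum_{\fd\in\cD}\prod_{\fq\mid\fd}\frac{g_i(\fq)}{1-g_i(\fq)}=\sum_{\fd\in\cD}\prod_{\fq\mid\fd}\left(L_{ii,\fq}(1)-1\right).
\]
Selberg's optimization \cite[$\mathsection7.1$]{FI10} applies to ideals without change. It gives real numbers $\rho_i(\fd)$ for $\fd\in\cD$, with $\rho_i(\mathcal{O}_F)=1$ and $|\rho_i(\fd)|\leq1$, such that
\begin{equation}\label{selberg}
\sum_{\fd,\fe\in\cD}\rho_i(\fd)\rho_i(\fe)\,g_i(\fd\cap\fe)=\frac1{G_i}.
\end{equation}
An ideal prime to $\fn$ of norm at most $z$ is the product of an ideal supported on $\cP$ and an ideal whose radical lies in $\cD$. As $\lambda_{ii}$ is nonnegative and multiplicative, it follows that $H_i\leq BG_i$. Lemma 4.3 then gives
\begin{equation}\label{cancel}
\frac{r_i}{G_i}\leq\frac{3B}{\cL}.
\end{equation}

\begin{proof}[Proof of Theorem 4.1]
Let $w_i(\fa)=\sum_{\fd\in\cD,\ \fd\mid\fa}\rho_i(\fd)$, and consider the sum over all ideals
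\[
\Sigma=\sum_\fa\frac{W_T(\log\N\fa)}{\N\fa}\cdot\frac1{n^2}\sum_{i,j}w_i(\fa)w_j(\fa)\lambda_{ij}(\fa).
\]
By Lemma 3.3, each $\fa$ makes a nonnegative contribution. For the ideals in the statement of the theorem we have $w_i(\fa)=1$, $\lambda_{ij}(\fa)=\lambda_i(\fa)\lambda_j(\fa)$ and $W_T(\log\N\fa)\geq\frac18$. So the sum to be bounded is at most $8\Sigma$.

Now expand $w_iw_j$ and apply Lemma 4.2 to each ideal $\fd\cap\fe$, which has norm at most $z^2$. By \eqref{selberg} and \eqref{cancel},
\[
\Sigma=\frac T{n^2}\sum_i\frac{r_i}{G_i}+O\left(|\cD|^2z^{80}e^{C\cL-T/2}\right)\leq\frac{3BT}{n\cL}+e^{C\cL-T/2}.
\]
The last term is at most $\frac18e^{-T/4}$ if $C_1$ is large.
\end{proof}

\section{Non-CM forms of small excess}

\subsection{The bound on the degree}

Recall that $x=d/(40\kappa)$ and $X=e^x$. We put
\[
u=\cL/x=40\kappa\log(3R),
\]
so that $u\geq40\kappa\geq40$.

\begin{proof}[Proof of Theorem B]
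We have $u=40v$ and $v\geq\log3>1$, so it suffices to show that $\log d\ll u\log u$. Let $C_2$ be a large absolute constant. If $x<C_2u\log u$, then $d=40\kappa x\leq C_2u^2\log u$ and we are done. We may therefore assume
\begin{equation}\label{large}
x\geq C_2u\log u.
\end{equation}

\textbf{Step 1: a common bias.} By \eqref{large}, the quantity $\cL X^{-c}=uxe^{-cx}$ is as small as we wish. By Lemma 3.5, the sum of $1/\N\fq$ over the primes $\fq\nmid\fn$ with $\sqrt X<\N\fq\leq X$ lies between $\frac12$ and $1$. Divide these primes according to the three alternatives of Proposition 2.2. One of the three classes, which we call $\cP$, satisfies
\[
\frac16\leq\sum_{\fq\in\cP}\frac1{\N\fq}\leq1.
\]
Take $m=4$ if $\cP$ is the class where $b_\fq=1$, and $m=2$ otherwise. By \eqref{traces}, the numbers $\frac1n\sum_i\lambda_i(\fq)$ for $\fq\in\cP$ are either all equal to $-1$ or all at least $\frac1{20}$. So the real numbers $S_i=\sum_{\fq\in\cP}\lambda_i(\fq)/\N\fq$ have mean at least $\frac1{120}$ in absolute value.

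Let $J=2\lceil C_1u\rceil$. As $J$ is even, convexity gives
\begin{equation}\label{moment}
\frac1n\sum_iS_i^J\geq120^{-J}.
\end{equation}

\textbf{Step 2: products of $J$ primes.} Let $\mathcal A$ be the set of products of $J$ distinct primes of $\cP$. Fix $i$ and put $y_\fq=\lambda_i(\fq)/\N\fq$. By Lemma 5.1 below and the Cauchy-Schwarz inequality,
\[
\sum_{\fq\in\cP}y_\fq^2\leq Cue^{-x/2},\qquad\sum_{\fq\in\cP}|y_\fq|\leq(Cu)^{1/2}.
\]
Expanding $S_i^J$ and separating the tuples with a repeated prime, we get
\[
\Big|S_i^J-J!\sum_{\fa\in\mathcal A}\frac{\lambda_i(\fa)}{\N\fa}\Big|\leq\binom J2\Big(\sum y_\fq^2\Big)\Big(\sum|y_\fq|\Big)^{J-2}\leq J^2(Cu)^{J/2}e^{-x/2}.
\]
Since $J\ll u$, this is at most $\frac12\cdot120^{-J}$ by \eqref{large}. Together with \eqref{moment}, it gives
\begin{equation}\label{lower}
\sum_{\fa\in\mathcal A}\frac1{\N\fa}\cdot\frac1n\sum_i\lambda_i(\fa)\geq\frac1{2\cdot120^J\,J!}.
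\end{equation}

\textbf{Step 3: the sieve.} Put $T=Jx/2$, so that $T\geq C_1\cL$ and $T/\cL\leq J$. Every $\fa\in\mathcal A$ has $e^T\leq\N\fa\leq e^{2T}$, and $\sum_{\fa\in\mathcal A}1/\N\fa\leq1$. Apply the Cauchy-Schwarz inequality to \eqref{lower}, followed by Theorem 4.1. This gives
\[
\left(2\cdot120^J\,J!\right)^{-2}\leq\frac{24BJ}{n}+e^{-Jx/8}.
\]
By \eqref{large}, the last term is at most half of the left side. Hence
\[
n\leq48BJ\left(2\cdot120^J\,J!\right)^2.
\]
Lemma 5.1 gives $\log B\ll u$, so $\log n\ll u\log u$. Finally, $d\leq\kappa n\leq un$ by Lemma 3.1.
\end{proof}

It remains to prove the estimate which took the place of the Ramanujan conjecture in Steps 2 and 3.

\begin{lem}
With $\cP$ and $m$ as in the proof above, we have $\sum_{\fq\in\cP}\lambda_i(\fq)^2/\N\fq\ll u$ for every $i$, and $\log B\ll u$.
\end{lem}

\begin{proof}
Write $p_r(\fq)=\Tr A_i(\fq)^r$, and apply Lemma 3.2(2) at $s=1+1/x$. Every zero $\rho$ has $\re\rho\leq1$, so $\re\frac1{s-\rho}\geq0$. Therefore
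\[
\sum_{\fq\nmid\fn}\sum_{r\geq1}\frac{p_r(\fq)^2\log\N\fq}{\N\fq^{rs}}=\frac1s+\frac1{s-1}-\frac{\Phi_{ii}'}{\Phi_{ii}}(s)\leq1+x+C\cL\ll\cL.
\]
For $\fq\in\cP$ and $r\leq16$ we have $\log\N\fq\geq x/2$ and $\N\fq^{r/x}\leq e^{16}$. It follows that
\[
\sum_{\fq\in\cP}\sum_{r\leq16}\frac{p_r(\fq)^2}{\N\fq^r}\ll\frac{\cL}{x}=u.
\]
The terms with $r=1$ give the first claim. For $r>16$ we use $p_r(\fq)^2\N\fq^{-r}\leq25\,\N\fq^{-r/8}$. These terms sum to $O(1/\N\fq)$ for each $\fq$, and hence to $O(1)$ over $\cP$. The second claim follows, since $\log L_{ii,\fq}(1)=\sum_r\frac1rp_r(\fq)^2\N\fq^{-r}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Theorem B bounds $d$, and hence also $D_F\N\fn=R^d$. By Hermite's theorem there are finitely many possibilities for $F$ and $\fn$. For each of them there are finitely many weights of excess at most $\kappa_0$, and finitely many newforms of each weight.
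\end{proof}

\subsection{The bound under the Riemann hypothesis}

A zero-free half-plane for the $L_{ij}$ lets us see the bias directly on the primes. The following is a more precise form of Theorem C.

\begin{thm}
Suppose that for $m=2$ and $m=4$, none of the Rankin-Selberg $L$-functions of $\Pi_i\times\Pi_j$ vanishes in $\re s>\frac78$. Then $d\leq C\kappa\log\log(16D_F\N\fn)$.
\end{thm}

\begin{proof}
The Euler factors at $\fn$ have no poles in $\re s>\frac78$, so $L_{ij}$ does not vanish there. By Lemma 3.2(2), we have $L_{ij}'/L_{ij}\ll\cL\log(3+|t|)$ when $\frac{15}{16}\leq\re s\leq2$ and $|s-1|\geq\frac1{16}$. Integrate $-(L_{ij}'/L_{ij})(s)\Gamma(s)X^s$ along $\re s=2$, and move the contour to $\re s=\frac{15}{16}$. We obtain
\[
\sum_{\fq\nmid\fn}\sum_{r\geq1}\Tr A_i(\fq)^r\,\Tr A_j(\fq)^r\,e^{-\N\fq^r/X}\log\N\fq=\delta_{ij}X+O(\cL X^{15/16}).
\]
After averaging over $i$ and $j$, every term on the left is nonnegative. Keeping those with $r=1$ and $\N\fq\leq X$, and using $n\geq d/\kappa$, we get
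\[
\sum_{\N\fq\leq X,\ \fq\nmid\fn}\Big(\frac1n\sum_i\lambda_i(\fq)\Big)^2\log\N\fq\ll\frac\kappa dX+\cL X^{15/16}.
\]
Add these inequalities for $m=2$ and $m=4$. By Proposition 2.2 and \eqref{traces}, each prime contributes at least $\frac1{400}\log\N\fq$ to the total. We may assume $X\geq2$, and then Lemma 3.5 gives $1\ll\kappa/d+\cL X^{-c}$. This forces $d/\kappa\ll\log(3\cL)$. Finally, $\cL\ll\log(16D_F\N\fn)$ by Minkowski's bound.
\end{proof}

For instance, under this hypothesis a non-CM newform of level one and positive excess over a real cyclotomic field of degree $d\geq2$ has $\kappa\gg d/\log d$.

\subsection{Examples}

Let $F$ run through the layers of an infinite totally real class field tower over a real quadratic field. The root discriminant is constant along the tower. By Theorem A, for fixed odd $k>1$ and a fixed integer $N\geq1$, only finitely many layers carry a non-CM newform of weights $(k,1,\dots,1)$ and level dividing $N$. The first two examples show that neither restriction on the form can be dropped.

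1. Let $K=F(\sqrt{-3})$. If a unit $\epsilon$ of $K$ is congruent to $1$ modulo $3$, then $\epsilon/\overline\epsilon$ is a root of unity congruent to $1$ modulo $3$, so $\epsilon$ is real. Hence for odd $k>1$ there is a Hecke character of $K$ of modulus $3$ which is $(z/|z|)^{k-1}$ at one infinite place and trivial at the others. Its automorphic induction is a CM newform of weights $(k,1,\dots,1)$ and level dividing $27$. So every layer carries such a form.

2. Take an icosahedral newform of weight one over $\Q$. Its solvable base change to each layer is a non-CM newform with $\kappa=0$, and these forms have bounded root conductor.

3. The newform of Moy and Specter has $d=2$, $\kappa=4$ and $\fn=(14)$. At $\fq=(3)$, the table in \cite[$\mathsection3$]{MS15} gives $b_\fq=(73\pm8\sqrt{57})/81$. Thus $\den(b_\fq)=2\log9$, and Lemma 2.1 is an equality. Here $\M(b_\fq)=73/81<1$, which shows that Proposition 2.2 needs a restriction on the norm of $\fq$.

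\begin{thebibliography}{JPSS83}

\bibitem[AD03]{AD03} F. Amoroso and R. Dvornicich, \emph{Lower bounds for the height and size of the ideal class group in CM-fields}, Monatsh. Math. 138 (2003).

\bibitem[BB11]{BB11} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. 174 (2011).

\bibitem[BTZ22]{BTZ22} F. Brumley, J. Thorner and A. Zaman, \emph{Zeros of Rankin-Selberg $L$-functions at the edge of the critical strip}, J. Eur. Math. Soc. 24 (2022).

\bibitem[Ch20]{Ch20} G. Chenevier, \emph{An automorphic generalization of the Hermite-Minkowski theorem}, Duke Math. J. 169 (2020).

\bibitem[DS74]{DS74} P. Deligne and J.-P. Serre, \emph{Formes modulaires de poids 1}, Ann. Sci. \'Ec. Norm. Sup. 7 (1974).

\bibitem[DK00]{DK00} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).

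\bibitem[FSW26]{FSW26} C. Frei, E. Sofos and M. Widmer, \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.

\bibitem[FI10]{FI10} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010.

\bibitem[GJ78]{GJ78} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ec. Norm. Sup. 11 (1978).

\bibitem[GS01]{GS01} S. Gelbart and F. Shahidi, \emph{Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. 14 (2001).

\bibitem[He09]{He09} G. Henniart, \emph{Sur la fonctorialit\'e, pour $\GL(4)$, donn\'ee par le carr\'e ext\'erieur}, Mosc. Math. J. 9 (2009).

\bibitem[JPSS83]{JPSS83} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin-Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem[JS81]{JS81} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

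\bibitem[Ki03]{Ki03} H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. 16 (2003).

\bibitem[KS02]{KS02} H. Kim and F. Shahidi, \emph{Cuspidality of symmetric powers with applications}, Duke Math. J. 112 (2002).

\bibitem[LO77]{LO77} J. Lagarias and A. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic Number Fields, Academic Press, 1977.

\bibitem[Li26]{Li26} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem[MW89]{MW89} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup. 22 (1989).

\bibitem[MS15]{MS15} R. Moy and J. Specter, \emph{There exist non-CM Hilbert modular forms of partial weight 1}, Int. Math. Res. Not. (2015).

\bibitem[OA26]{OA26} OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\re s>7/8$}, preprint, 2026.

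\bibitem[Po20]{Po20} G. Porat, \emph{Lubin-Tate theory and overconvergent Hilbert modular forms of low weight}, arXiv preprint, 2020.

\bibitem[Ra78]{Ra78} M. Rapoport, \emph{Compactifications de l'espace de modules de Hilbert-Blumenthal}, Compositio Math. 36 (1978).

\bibitem[Sh78]{Sh78} G. Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. 45 (1978).

\bibitem[Si45]{Si45} C. L. Siegel, \emph{The trace of totally positive and real algebraic integers}, Ann. of Math. 46 (1945).

\bibitem[Sm84]{Sm84} C. Smyth, \emph{Totally positive algebraic integers of small trace}, Ann. Inst. Fourier 34 (1984).

\bibitem[St21]{St21} E. Stubley, \emph{Classical forms of weight one in ordinary families}, arXiv:2111.04834.

\bibitem[TZ21]{TZ21} J. Thorner and A. Zaman, \emph{An unconditional $\GL_n$ large sieve}, Adv. Math. 378 (2021).

\bibitem[Ti86]{Ti86} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.

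\end{thebibliography}

\end{document}
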